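\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}

\title{The Erd\H os--Sauer problem for arbitrary sets of degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How many edges can an $n$-vertex graph have if it contains no subgraph all of whose degrees lie in a given set $D$? For $D=\{k\}$ with $k\geq 3$ this is the problem of Erd\H os and Sauer, and Janzer and Sudakov showed that the answer has order $n\log\log n$. We determine the answer for every set $D$ with $\min D\geq 3$, up to a factor depending only on $\min D$. It is linear precisely when $D$ is infinite and its consecutive elements have bounded ratio. In particular, a large constant average degree forces a subgraph in which every degree is an odd prime. For the factorials the answer has order $n\log^* n$, and arbitrarily slowly growing superlinear functions occur.

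The main new tool is a factor theorem for very unbalanced bipartite graphs. Its proof uses effective resistances and the solution of the Kadison--Singer problem.
\end{abstract}

\section{Introduction}

Subgraphs with prescribed degrees are a classical topic in graph theory. If the subgraph has to be spanning and every vertex is given one admissible degree, then Tutte's $f$-factor theorem \cite{Tut52} decides whether it exists. Lov\'asz \cite{Lov72} and Cornu\'ejols \cite{Cor88} extended this theory to sets of admissible degrees which never skip two consecutive values. This paper concerns the extremal side of the subject, where the subgraph need not be spanning and the gaps may be arbitrarily long.

Let $D$ be a non-empty set of positive integers. A \emph{$D$-subgraph} is a non-empty subgraph in which the degree of every vertex belongs to $D$. We write $\ex(n,D)$ for the largest number of edges in an $n$-vertex graph with no $D$-subgraph. If $D$ contains $1$ or $2$, then $\ex(n,D)<n$, so the interesting case is $\min D\geq 3$.

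The case $D=\{k\}$ was raised by Erd\H os and Sauer \cite{Erd75} in 1975. Pyber \cite{Pyb85} proved an upper bound of order $n\log n$, and Pyber, R\"odl and Szemer\'edi \cite{PRS95} gave a construction with $\Omega(n\log\log n)$ edges. Janzer and Sudakov \cite{JS23} showed that this construction is optimal up to a constant factor.

\begin{theorem}[Pyber--R\"odl--Szemer\'edi \cite{PRS95}, Janzer--Sudakov \cite{JS23}] \label{thm:JS}
For every fixed $k\geq 3$, we have $\ex(n,\{k\})=\Theta(n\log\log n)$.
\end{theorem}

\noindent
The dependence on $k$ was later found by Chakraborti, Janzer, Methuku and Montgomery \cite{CJMM}.

At the other extreme, the algebraic method gives linear bounds when $D$ is dense. Alon, Friedland and Kalai \cite{AFK84} proved that if $q$ is a prime power and $D$ consists of all multiples of $q$, then $\ex(n,D)\leq (q-1)n$. Shirazi and Verstra\"ete \cite{SV08} treated sets which contain more than half of the possible degrees. For sparse infinite sets such as the odd primes or the squares, we are not aware of an earlier bound better than that of Theorem \ref{thm:JS}. By contrast, the corresponding question for cycle lengths has a long history, which runs from Bollob\'as's theorem on arithmetic progressions \cite{Bol77} to the theorem of Liu and Montgomery \cite{LM23} on powers of two and much sparser sequences.

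We determine the order of magnitude of $\ex(n,D)$ for every $D$. The answer depends on where the large multiplicative gaps of $D$ begin. For a real number $x\geq 1$, let
$$g_D(x)=\min\{q\in D: D\cap (q,xq]=\emptyset\},$$
with $g_D(x)=\infty$ if there is no such $q$. This function is non-decreasing. Define a sequence by
\begin{equation} \label{eqn:z}
z_0=2,\qquad z_{i+1}=z_i^2\, g_D(z_i),
\end{equation}
where all terms following an infinite term are infinite. For $n\geq 2$, let $\ell_D(n)$ be the number of indices $i\geq 0$ with $z_i\leq n$. Note that $1\leq \ell_D(n)\leq 1+\log\log n$.

\begin{theorem} \label{thm:main}
For every $k\geq 3$ there is a constant $C=C(k)$ such that, for every set $D$ with $\min D=k$ and every $n\geq 2$,
$$\frac{1}{108}\, n\,\ell_D(n)\leq \ex(n,D)\leq C n\,\ell_D(n).$$
Moreover, every graph with maximum degree $\Delta\geq 2$ and average degree at least $C\ell_D(\Delta)$ has a $D$-subgraph.
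\end{theorem}

For $D=\{k\}$ we have $z_{i+1}=kz_i^2$, and we recover Theorem \ref{thm:JS}. In general, it is the size of the gaps of $D$, and not the size of the graph, that is responsible for the double logarithm.

\begin{corollary} \label{cor:linear}
Let $\min D=k\geq 3$. Then $\ex(n,D)=O(n)$ if and only if $D$ is infinite and the ratios of its consecutive elements are bounded. If these ratios are at most $\rho$, where $\rho\geq 4$, then every graph with average degree at least $C'(k)\log\log\rho$ has a $D$-subgraph. This dependence on $\rho$ is best possible.
\end{corollary}

Indeed, if $D$ is finite or has unbounded ratios, then every $z_i$ is finite, so $\ell_D(n)\to\infty$. If $D$ is infinite with ratios at most $\rho$, then $g_D(x)=\infty$ for $x\geq\rho$, so $\ell_D(n)\leq 2+\log\log\rho$. For an integer $\rho$ and $D=\{k,k\rho,k\rho^2,\dots\}$, we have $g_D(x)=k$ for $x<\rho$, so $\ell_D(n)\geq \log\log\rho-O_k(1)$ when $n\geq\rho$.

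The following examples can be read off from (\ref{eqn:z}) in the same way. In each of them, elements smaller than $3$ are omitted.

\begin{center}
\begin{tabular}{ll}
\hline
$D$ & order of $\ex(n,D)$ \\
\hline
the primes, the squares, or the powers of a fixed integer $q\geq 2$ & $n$ \\
the factorials & $n\log^* n$ \\
the numbers $2^{i^2}$ & $n\log\log\log n$ \\
the numbers $2^{2^i}$, or any finite set & $n\log\log n$ \\
\hline
\end{tabular}
\end{center}

\noindent
In Section \ref{sec:concluding} we show that a wide range of other growth rates between $n$ and $n\log\log n$ occur as well.

Our proof builds on the earlier work on Theorem \ref{thm:JS}. The lower bound uses the random graph of \cite{PRS95}, with its parameters adapted to $D$, and the upper bound starts with the cleaning and sampling ideas of \cite{JS23}. The new difficulty is that we cannot pass to an almost-regular subgraph, since a graph of constant average degree need not have a dense one. We therefore have to produce exact degrees at vertices whose degrees lie on many different scales. This is the purpose of our key lemma.

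\medskip

Section \ref{sec:overview} outlines the argument and Section \ref{sec:prelim} collects the tools. We prove the key lemma in Section \ref{sec:key}, the upper bound in Section \ref{sec:upper} and the lower bound in Section \ref{sec:lower}. Section \ref{sec:concluding} contains some further results and questions.

\textbf{Notation.} We write $\log$ for the binary logarithm, $\ln$ for the natural logarithm and $\log^*$ for the iterated logarithm. In a graph $G$, we denote the neighbourhood of $v$ by $N(v)$, its degree by $d_G(v)$, and the number of common neighbours of $v$ and $v'$ by $d_G(v,v')$. If $X$ is a set of vertices, then $d_X(v)=|N(v)\cap X|$. For a function $f$ and a subset $U$ of its domain, $f(U)$ stands for $\sum_{u\in U}f(u)$.

\section{An outline of the proof} \label{sec:overview}

The lower bound explains the form of the answer. Take a set $B$ and layers $A_1,A_2,\dots$, and join every vertex of $B$ to a random vertex of each layer. We choose the sizes so that the degrees in $A_j$ lie at the top of a gap of $D$ whose ratio is a large power of the degrees in $A_{j-1}$. Suppose that a $D$-subgraph uses a proportion $p$ of $B$. Layers with degrees much smaller than $1/p$ contribute few edges, because the graph is locally sparse. Layers whose gap has ratio much larger than $1/p$ also contribute few edges, because their degrees must drop below the gap. At most one layer is of neither type, and this is not enough to give the vertices of $B$ degree three. The number of layers that fit into $n$ vertices has order $\ell_D(n)$.

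For the upper bound, we pass to a bipartite graph with parts $A$ and $B$ and divide $A$ into $O(\ell_D(\Delta))$ classes according to degree. Then there is a class in which many vertices of $B$ have $r$ neighbours, where $r$ is a large constant. The classes are of two kinds. In a \emph{narrow} class, all degrees agree up to a small power. Here random sampling gives an almost-regular subgraph, and hence a $k$-regular one, as in \cite{JS23}. In a \emph{wide} class, the degrees may be arbitrarily far apart, but each of them agrees up to a small power with an element of $D$. Here sampling gives a subgraph in which a typical $a\in A$ has degree of order $t(a)$ for some $t(a)\in D$.

It remains to find a subgraph in which every $a\in A$ has degree exactly $t(a)$ and every $b\in B$ has degree exactly $k$. Once we have decided which vertices of $B$ to use, this is a flow problem. A fractional choice of these vertices is easy to write down, and it can be rounded with an error of at most $k$ at each vertex of $A$. However, the errors on one side of a cut can add up to far more than the cut is able to carry.

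To avoid this, we first pass to a subgraph in which all effective resistances are small. The Kadison--Singer theorem then splits $B$ into parts which receive nearly equal shares of every degree and every cut. From these parts we form a small set $P$, a much smaller set $F$, and the remainder $Q$. All vertices of $P$ will be used. We round the fractional choice on $Q$ without regard to the cuts, and cancel the resulting errors \emph{exactly} by a fractional choice on $F$. We then round the choice on $F$ along a spanning tree. The error across any cut is now bounded in terms of the share of that cut belonging to $F$. Since the share of $P$ is much larger, a flow through $P$ repairs it.

Several of these ingredients have appeared in other settings. Decompositions into pieces of small effective resistance were studied in \cite{AALO18}, and the Kadison--Singer theorem was used to find thin subgraphs in \cite{HO14}. Wang and Yu \cite{WY26} recently combined that theorem with flows to find regular spanning subgraphs with good expansion.

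\section{Preliminaries} \label{sec:prelim}

We use the following result to find regular subgraphs when the maximum degree is small.

\begin{theorem}[Pyber--R\"odl--Szemer\'edi \cite{PRS95}] \label{thm:PRS}
For every $k$ there is a constant $C_0=C_0(k)$ such that, for all $\Delta\geq 2$, every graph with maximum degree at most $\Delta$ and average degree at least $C_0\log\Delta$ has a $k$-regular subgraph.
\end{theorem}

The next lemma is a version of \cite[Lemma 3.2]{JS23} in which the codegree bound depends on the vertex. Its proof is essentially the same.

\begin{lemma} \label{lem:codegree}
Every $K_{k,k}$-free bipartite graph $G$ with parts $A$ and $B$ has a spanning subgraph $G'$ such that $e(G')\geq e(G)/(k+1)$ and $d_{G'}(a,a')\leq k\,d_G(a)^{1-1/k}$ for all distinct $a,a'\in A$.
\end{lemma}

\begin{proof}
By \cite[Lemma 3.1]{JS23}, a $K_{k,k}$-free bipartite graph with parts $S$ and $T$, in which all vertices of $S$ have degree at least $k|T|^{1-1/k}$, has at most $k|T|$ edges. Process the vertices of $A$ in non-decreasing order of $d_G$. When we reach $a$, let $T$ be its current neighbourhood, let $S$ be the set of later vertices with more than $k|T|^{1-1/k}$ neighbours in $T$, and delete all edges between $S$ and $T$. This removes at most $k|T|$ edges, and the $|T|$ edges at $a$ are never removed afterwards. So the final graph $G'$ satisfies $e(G)-e(G')\leq ke(G')$. If $a$ precedes $a'$, then $d_{G'}(a,a')\leq k\,d_G(a)^{1-1/k}\leq k\,d_G(a')^{1-1/k}$.
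\end{proof}

We need two standard rounding statements. The first is the max-flow min-cut theorem for the network in which the edges of $H$ have capacity $1$, each $a\in A$ supplies $t(a)$ units and each $b\in B$ demands $k$ units.

\begin{lemma} \label{lem:flow}
Let $H$ be a bipartite graph with parts $A$ and $B$, and let $t:A\to\mathbb{Z}_{\geq 0}$ satisfy $t(A)=k|B|$. If $t(U)\leq\sum_{b\in B}\min(k,d_U(b))$ for all $U\subset A$, then $H$ has a spanning subgraph in which every $a\in A$ has degree $t(a)$ and every $b\in B$ has degree $k$.
\end{lemma}

\begin{lemma}[Beck--Fiala \cite{BF81}] \label{lem:BF}
For each $b$ in a finite set $X$, let $y_b\in[0,1]$ and let $p_b:A\to\mathbb{R}_{\geq 0}$ satisfy $p_b(A)=k$. Then there is a set $X'\subset X$ such that $\big|\sum_{b\in X'}p_b(a)-\sum_{b\in X}y_bp_b(a)\big|\leq k$ for all $a\in A$.
\end{lemma}

\begin{proof}
Call $b$ \emph{floating} if $0<y_b<1$, and call $a$ \emph{heavy} if the sum of $p_b(a)$ over the floating $b$ exceeds $k$. If there are floating elements, then they outnumber the heavy ones. So we can move the floating $y_b$, preserving $\sum_b y_bp_b(a)$ for every heavy $a$, until one of them reaches $0$ or $1$. Repeat this until nothing floats. From the moment that $a$ is not heavy, its sum changes by at most $k$.
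\end{proof}

Let $\Gamma$ be a multigraph with Laplacian $L$. The \emph{resistance} of an edge $e=aa'$ is
$$R(e)=(1_a-1_{a'})^{\mathsf T}L^{+}(1_a-1_{a'}),$$
where $L^+$ is the pseudoinverse of $L$. We use three classical facts (see, e.g., \cite{LP16}). First, $R(e)$ is the proportion of maximal spanning forests of $\Gamma$ which contain $e$. Second, $R(e)$ does not decrease on passing to a subgraph containing $e$. Third, $R(e)\geq 1/d_\Gamma(a)$.

For a bipartite graph $H$ with parts $A$ and $B$, let $\Gamma(H)$ be the multigraph on $A$ to which every $b\in B$ contributes a clique on $N(b)$. For $X\subset B$ and $U\subset A$, let
$$\partial_X(U)=\sum_{b\in X}d_U(b)\,d_{A\setminus U}(b).$$
This is the number of edges of $\Gamma(H)$ between $U$ and $A\setminus U$ that are contributed by $X$.

The next theorem was proved by Marcus, Spielman and Srivastava \cite{MSS15} for matrices of rank one. The extension to arbitrary rank is due to Cohen, Br\"and\'en and Bownik; see \cite[Theorem 6.1]{Bra18} and \cite[Theorem 1.1]{Bow24}.

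\begin{theorem} \label{thm:KS}
Let $X_1,\dots,X_N$ be independent random positive semidefinite matrices, each taking finitely many values. If $\sum_i\mathbb{E}[X_i]\preceq I$ and $\mathbb{E}[\tr X_i]\leq\delta$ for all $i$, then $\|\sum_iX_i\|\leq(1+\sqrt{\delta})^2$ with positive probability.
\end{theorem}

We apply it to split degrees and cuts at the same time.

\begin{lemma} \label{lem:split}
Let $r$ and $m$ be positive integers and let $\eps>0$ be sufficiently small in terms of them. Let $H$ be a bipartite graph with parts $A$ and $B$, where $|A|\geq 2$ and $d_H(b)\leq r$ for all $b\in B$. Suppose that $\Gamma(H)$ is connected and that all its edges have resistance at most $\eps$. Then $d_H(a)\geq 1/(r\eps)$ for all $a\in A$, and there is a partition $B=B_1\cup\dots\cup B_m$ such that
$$\frac{d_H(a)}{2m}\leq d_{B_i}(a)\leq\frac{2d_H(a)}{m}\qquad\text{and}\qquad \frac{\partial_B(U)}{2m}\leq\partial_{B_i}(U)\leq\frac{2\partial_B(U)}{m}$$
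for all $i$, all $a\in A$ and all $U\subset A$.
\end{lemma}

\begin{proof}
The first assertion holds because $1/\eps\leq d_{\Gamma(H)}(a)\leq r\,d_H(a)$. Let $L_b$ be the Laplacian of the clique contributed by $b$, and let $L=\sum_bL_b$. As $\Gamma(H)$ is connected, $L$ is positive definite on the space $V$ of vectors with coordinate sum zero. Let $T_b$ be the operator on $V\oplus\mathbb{R}^A$ which acts on $V$ as $L^{-1/2}L_bL^{-1/2}$, and on $\mathbb{R}^A$ as the diagonal matrix with entries $1/d_H(a)$ for $a\in N(b)$ and $0$ elsewhere. Then $\sum_bT_b=I$. The trace of $T_b$ on $V$ is the sum of the resistances of the edges contributed by $b$. Hence $\tr T_b\leq r^2\eps+r\cdot r\eps=2r^2\eps$.

Let $X_b$ be a block diagonal matrix with $m$ blocks, in which a uniformly random block equals $mT_b$ and the others are zero. Theorem \ref{thm:KS}, with $\delta=2mr^2\eps$, gives a partition of $B$ such that
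$$\sum_{b\in B_i}T_b\preceq\frac{(1+\sqrt\delta)^2}{m}I\preceq\Big(\frac1m+\frac1{2m^2}\Big)I$$
for every $i$. Subtracting $m-1$ of these sums from $I$ shows that the remaining one is at least $\frac{1}{2m}I$. Restricting to $\mathbb{R}^A$ gives the bounds on the degrees. Restricting to $V$ gives $\frac1{2m}L\preceq\sum_{b\in B_i}L_b\preceq\frac2mL$, and evaluating these quadratic forms at $1_U$ gives the bounds on the cuts.
\end{proof}

\section{The key lemma} \label{sec:key}

Throughout this section, $k\geq 3$ and $r\geq 10^4k^2$ are integers and $\lambda=32r$. The key lemma turns approximate degrees into exact ones. It places no upper bound on the targets $t(a)$ or on their ratios, and it makes no assumption about their arithmetic.

\begin{lemma} \label{lem:key}
There is $T=T(k,r)$ for which the following holds. Let $G$ be a bipartite graph with parts $A$ and $B$, and let $t(a)\geq T$ be an integer for each $a\in A$. Suppose that $d_G(b)\leq r$ for all $b\in B$, that $d_G(a)\leq 12\lambda t(a)$ for all $a\in A$, and that
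$$e(G)>\tfrac14\big(\lambda t(A)+r|B|\big).$$
Then $G$ has a non-empty subgraph in which every vertex $a$ from $A$ has degree $t(a)$ and every vertex from $B$ has degree $k$.
\end{lemma}

We begin with the case where the resistances are small. In this case the subgraph can be chosen to contain all of $A$.

\begin{lemma} \label{lem:factor}
There is $\eps=\eps(k,r)>0$ for which the following holds. Let $H$ be a bipartite graph with non-empty parts $A$ and $B$, and let $t:A\to\mathbb{Z}_{>0}$. Suppose that
\begin{itemize}
\item[(a)] $1000k\leq d_H(b)\leq r$ for all $b\in B$,
\item[(b)] $\lambda t(a)/8\leq d_H(a)\leq 12\lambda t(a)$ for all $a\in A$,
\item[(c)] $\Gamma(H)$ is connected and all its edges have resistance at most $\eps$, and
\item[(d)] $k$ divides $t(A)$.
\end{itemize}
Then, for some $B^*\subset B$, there is a subgraph with vertex set $A\cup B^*$ in which every $a\in A$ has degree $t(a)$ and every $b\in B^*$ has degree $k$.
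\end{lemma}

\begin{proof}
Let $h=100\lambda$ and $m=8khr^2$. Take $\eps$ small enough for Lemma \ref{lem:split} and at most $1/(8kmr^2)$, and let $B_1,\dots,B_m$ be the partition given by that lemma. Let $F=B_1$, let $P$ be the union of $m/h=8kr^2$ other parts, and let $Q$ be the union of the remaining parts, of which there are at least $m/2$. By (b) and Lemma \ref{lem:split}, every $a\in A$ satisfies
\begin{equation} \label{eqn:degrees}
d_P(a)\leq \frac{t(a)}{4},\qquad 4kr\leq d_F(a)\leq\frac{t(a)}4,\qquad r\,t(a)\leq d_Q(a)\leq 384r\,t(a),
\end{equation}
and every $U\subset A$ satisfies
\begin{equation} \label{eqn:thin}
\partial_P(U)\geq 8kr^2\cdot\frac{\partial_B(U)}{2m}\geq 2kr^2\,\partial_F(U).
\end{equation}

An \emph{assignment} for a vertex $b\in B$ is a function $p_b:A\to[0,1]$ which vanishes outside $N(b)$ and satisfies $p_b(A)=k$.

\medskip

\noindent\emph{Claim.} Let $X\in\{Q,F\}$ and let $s:A\to\mathbb{R}$ be such that $w(a)=s(a)/d_X(a)$ lies in $[\frac1{1000r},\frac1r]$ for all $a\in A$. Then there are assignments $p_b$ and numbers $y_b\in[0,1]$, for $b\in X$, such that $\sum_{b\in X}y_bp_b=s$.

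\medskip

\noindent\emph{Proof of Claim.} Let $y_b=w(N(b))/k$. By (a), we have $1/r\leq y_b\leq 1$. Hence $p_b(a)=w(a)/y_b$, for $a\in N(b)$, defines an assignment, and $\sum_{b\in X}y_bp_b(a)=d_X(a)w(a)=s(a)$. $\Box$

\medskip

For $b\in P$, we use the uniform assignment, which equals $k/d_H(b)$ on $N(b)$. Set $s_0(a)=d_F(a)/(2r)$; this is the amount that we reserve for $F$. Let
$$s_Q=t-s_0-\sum_{b\in P}p_b.$$
By (\ref{eqn:degrees}), we have $t(a)/2\leq s_Q(a)\leq t(a)$, and therefore $s_Q(a)/d_Q(a)\in[\frac1{768r},\frac1r]$. Apply the Claim to $Q$ and $s_Q$, and round the resulting numbers $y_b$ using Lemma \ref{lem:BF}. We obtain a set $Q'\subset Q$ such that the function
$$s_F=t-\sum_{b\in P\cup Q'}p_b$$
differs from $s_0$ by at most $k$ at every vertex. As $s_0(a)\geq 2k$, it follows that $s_F(a)/d_F(a)\in[\frac1{4r},\frac1r]$. A second application of the Claim gives assignments $p_b$ and numbers $y_b\in[0,1]$, for $b\in F$, such that
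\begin{equation} \label{eqn:exact}
\sum_{b\in P\cup Q'}p_b+\sum_{b\in F}y_bp_b=t.
\end{equation}
Summing over $A$ and using (d), we see that $\sum_{b\in F}y_b$ is an integer.

We now round these numbers. By (c) and Lemma \ref{lem:split}, we have $\partial_F(U)>0$ for every non-empty proper subset $U$ of $A$. So the edges contributed by $F$ contain a spanning tree of $\Gamma(H)$. Root this tree, and for each of its edges $f$ let $A_f$ be the set of vertices below $f$. Order $A$ by depth-first search, so that every $A_f$ is an interval. Choose a vertex $o(b)\in N(b)$ for each $b\in F$, and list $F$ as $b_1,b_2,\dots$ in non-decreasing order of $o(b)$. With $Y_i=y_{b_1}+\dots+y_{b_i}$ and $Y_0=0$, define
$$\xi_{b_i}=\lfloor Y_i\rfloor-\lfloor Y_{i-1}\rfloor\in\{0,1\}\qquad\text{and}\qquad \eta(a)=\sum_{b\in F:\,o(b)=a}(\xi_b-y_b).$$
Then $\eta(A)=0$, and $|\eta(A_f)|\leq 1$ for every tree edge $f$. For any $U\subset A$, the function $1_U$ is a constant plus a signed sum of the functions $1_{A_f}$, taken over the tree edges $f$ between $U$ and $A\setminus U$. Hence $|\eta(U)|\leq\partial_F(U)$.

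If $N(b)$ lies inside $U$ or outside $U$, then $p_b(U)=k\cdot 1_U(o(b))$. There are at most $\partial_F(U)$ other vertices $b\in F$, and for each of them the two sides of this equation differ by at most $k$. Therefore
\begin{equation} \label{eqn:error}
\Big|\sum_{b\in F}(\xi_b-y_b)p_b(U)\Big|\leq k|\eta(U)|+k\,\partial_F(U)\leq 2k\,\partial_F(U).
\end{equation}

Let $B^*=P\cup Q'\cup\{b\in F:\xi_b=1\}$. Taking $U=A$ in (\ref{eqn:error}) and using (\ref{eqn:exact}), we get $k|B^*|=t(A)$. It remains to check the cut condition of Lemma \ref{lem:flow}, so fix $U\subset A$. Every $b\in B^*$ satisfies $\min(k,d_U(b))\geq p_b(U)$. For $b\in P$ there is some room to spare. Writing $j=d_U(b)$ and $q=d_H(b)$, we have
$$\min(k,j)-p_b(U)=\min(k,j)-\frac{kj}{q}\geq\frac{j(q-j)}{r^2}.$$
Indeed, the middle expression is at least $j/2$ if $j\leq k$, and at least $(q-j)/r$ if $j>k$. Together with (\ref{eqn:exact}), (\ref{eqn:error}) and (\ref{eqn:thin}), this gives
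$$\sum_{b\in B^*}\min(k,d_U(b))\geq\sum_{b\in B^*}p_b(U)+\frac{\partial_P(U)}{r^2}\geq t(U)-2k\,\partial_F(U)+\frac{\partial_P(U)}{r^2}\geq t(U).$$
Thus Lemma \ref{lem:flow}, applied to $H[A\cup B^*]$, gives the required subgraph.
\end{proof}

To deduce the key lemma, we delete vertices until the resistances are small. We will have to remove a few more vertices at the end to satisfy condition (d), so the resistances must stay small after any such removal. We achieve this by averaging over random vertex subsets, a device familiar from the study of fault-tolerant spanners \cite{DK11}.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $\eps$ be given by Lemma \ref{lem:factor}. Partition $A$ into $k$ classes according to the residue of $t(a)$ modulo $k$. For one of these classes, say $A_0$, the graph $G_0=G[A_0\cup B]$ satisfies
\begin{equation} \label{eqn:class}
e(G_0)>\frac{\lambda}{4}t(A_0)+\frac{r}{4k}|B|.
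\end{equation}
Starting from $G_0$, perform the following operations for as long as possible. Here degrees refer to the current graph, and $\Gamma$ is its associated multigraph, in which deleted vertices of $A_0$ are regarded as isolated.
\begin{itemize}
\item[(i)] Delete a vertex $a\in A_0$ of degree less than $\lambda t(a)/8$.
\item[(ii)] Delete a vertex $b\in B$ of degree less than $r/(4k)$.
\item[(iii)] Delete a vertex $b\in B$ if, for some $S\subset A_0$ with $|S|<k$, an edge of $\Gamma-S$ contributed by $b$ has resistance greater than $\eps$ in $\Gamma-S$.
\end{itemize}
Operations (i) and (ii) remove at most $\lambda t(A_0)/8+r|B|/(4k)$ edges in total.

We bound the effect of (iii) using a potential. For a multigraph $\Gamma'$, let $\psi(\Gamma')\geq 0$ be the natural logarithm of the number of its maximal spanning forests, plus the number of edges in one such forest. Deleting an edge $e$ decreases $\psi$ by at least $R(e)$. Indeed, if $e$ is a bridge, then the decrease is $1=R(e)$, and otherwise it is $-\ln(1-R(e))$. Let
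$$\Psi=\mathbb{E}\big[\psi(\Gamma[W])\big],$$
where $W$ is a uniformly random subset of $A_0$. No operation increases $\Psi$. A forest can be specified by choosing at most one edge at each vertex, so initially
$$\Psi\leq\sum_{a\in A_0}\big(1+\ln(1+12r\lambda t(a))\big).$$

Consider an operation of type (iii), with witnesses $S$ and $e$. With probability at least $2^{-k-1}$, the set $W$ avoids $S$ and contains both ends of $e$. In that case $e$ has resistance greater than $\eps$ in $\Gamma[W]$. So the operation decreases $\Psi$ by at least $2^{-k-1}\eps$, while it removes at most $r$ edges of the bipartite graph. The total number of edges removed by (iii) is therefore at most
$$\frac{2^{k+1}r}{\eps}\sum_{a\in A_0}\big(1+\ln(1+12r\lambda t(a))\big)\leq\frac{\lambda}{8}t(A_0),$$
provided that $T$ is large enough. By (\ref{eqn:class}), some edge survives the process.

Let $H_1$ be a connected component of the final graph, and let $A_1=V(H_1)\cap A_0$. The vertices of $H_1$ in $B$ have degree at least $r/(4k)\geq 2500k$, so $|A_1|\geq 2500k$. Let $j\in\{0,\dots,k-1\}$ be the residue of $|A_1|$ modulo $k$. Take a spanning tree of the connected multigraph $\Gamma(H_1)$ and remove a leaf from it $j$ times. Let $S$ be the set of removed vertices and let $H=H_1-S$.

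We check the hypotheses of Lemma \ref{lem:factor} for $H$. Each vertex in $B$ has lost fewer than $k$ neighbours, which gives (a). The degrees in $A_1\setminus S$ have not changed, which gives (b). The multigraph $\Gamma(H)$ is a connected component of $\Gamma-S$ and operation (iii) is not available, which gives (c). Finally, $k$ divides $|A_1\setminus S|$ and all the targets are congruent modulo $k$, which gives (d). Lemma \ref{lem:factor} now completes the proof.
\end{proof}

\section{Completing the proof of the upper bound} \label{sec:upper}

The next lemma moves the degrees in $A$ close to values of our choice. It adapts the random regularization in \cite[Lemma 4.1]{JS23}, where the aim was to make these degrees equal.

\begin{lemma} \label{lem:sample}
Let $r$ be a positive integer, let $M\geq 1$ and let $0<\sigma\leq M^{-r}$. Let $H$ be a bipartite graph with non-empty parts $A$ and $B$ such that $d_H(b)=r$ for all $b\in B$ and $d_H(a,a')\leq d_H(a)/(rM^r)$ for all distinct $a,a'\in A$. Let $\theta:A\to[1,\infty)$ satisfy
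$$\sigma\, d_H(a)\leq\theta(a)\leq\sigma M\, d_H(a)\qquad\text{for all } a\in A.$$
Then $H$ has a subgraph $H'$ with parts $A'\subset A$ and $B'\subset B$ such that $d_{H'}(a)\leq 12\theta(a)$ for all $a\in A'$ and $e(H')>\frac14(\theta(A')+r|B'|)$.
\end{lemma}

\begin{proof}
Let $\alpha(a)=\sigma d_H(a)/\theta(a)\in[1/M,1]$. Put each $a\in A$ into $A'$ with probability $\alpha(a)$, and mark each $b\in B$ with probability $\sigma/\prod_{a\in N(b)}\alpha(a)\leq\sigma M^r\leq 1$, making all choices independently. Let $B'$ be the set of marked vertices $b$ with $N(b)\subset A'$. Then $\mathbb{P}(b\in B')=\sigma$ for every $b$, and
$$\mathbb{E}[\theta(A')]=\mathbb{E}[r|B'|]=\sigma e(H).$$

Fix an edge $ab$. For $b'\in N(a)\setminus\{b\}$, we have
$$\mathbb{P}(b'\in B'\mid b\in B')=\frac{\sigma}{\prod_{a'\in N(b)\cap N(b')}\alpha(a')}.$$
This equals $\theta(a)/d_H(a)$ if $a$ is the only common neighbour of $b$ and $b'$. By the codegree condition, there are at most $d_H(a)/M^r$ other choices of $b'$, and for each of them the probability is at most $M^r\theta(a)/d_H(a)$. Hence
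$$\mathbb{E}[d_{B'}(a)\mid b\in B']\leq 1+2\theta(a)\leq 3\theta(a).$$

Obtain $H'$ from $H[A'\cup B']$ by deleting all edges at the vertices $a$ with $d_{B'}(a)>12\theta(a)$. By Markov's inequality, every edge of $H$ belongs to $H'$ with probability at least $3\sigma/4$. So the expectation of $e(H')-\frac14(\theta(A')+r|B'|)$ is at least $\sigma e(H)/4>0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Since $\ell_D$ is non-decreasing, it suffices to prove the statement about maximum degree. Let $C_0$ be given by Theorem \ref{thm:PRS}, and choose $r\geq 10^4k^2$ with $r/2\geq C_0\log(12r)$. Let $\lambda$ and $T$ be as in Lemma \ref{lem:key}, and set $K=3k(r+1)$ and $s=2K^2+1$. Let $C$ be a multiple of $4$ which is sufficiently large in terms of these constants. None of the constants depends on $D$ except through $k$.

Let $G$ have maximum degree $\Delta$ and average degree at least $C\ell$, where $\ell=\ell_D(\Delta)$, and let $d=C\ell/4$. As $k\in D$, we may assume that $G$ has no $k$-regular subgraph. In particular, it is $K_{k,k}$-free.

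Take a bipartite subgraph of $G$ with minimum degree at least $d$, and name its parts $A$ and $B$ so that $|A|\leq|B|$. Keep exactly $d$ edges at each vertex of $B$, and let $\Delta_a$ be the degree of $a\in A$ in the resulting graph. Thus $\sum_{a\in A}\Delta_a=d|B|$. By Lemma \ref{lem:codegree}, this graph has a spanning subgraph $G_1$ with at least $d|B|/(k+1)$ edges in which
\begin{equation} \label{eqn:codeg}
d_{G_1}(a,a')\leq k\Delta_a^{1-1/k}\qquad\text{for all distinct } a,a'\in A.
\end{equation}
Fewer than half of the edges of $G_1$ meet vertices $a$ with $\Delta_a\leq d^K$. Otherwise these edges would form a graph with average degree at least $d/(2k+2)$ and maximum degree at most $d^K$, which has a $k$-regular subgraph by Theorem \ref{thm:PRS} because $d$ is large.

We divide the other vertices of $A$ into classes. Let $u_0=d^K$ and, for $j\geq 0$, let
$$M_j=u_j^{1/K},\qquad u_{j+1}=\max\big(u_jM_j,\,g_D(M_j)\big),\qquad A_j=\{a\in A:u_j<\Delta_a\leq u_{j+1}\}.$$
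As before, all terms following an infinite term are infinite.

We claim that $u_j\geq z_i$ implies $u_{j+s}\geq z_{i+1}$. Since $(1+1/K)^{K^2}\geq K$, any $K^2$ consecutive steps raise a term of the sequence $(u_j)$ to at least its $K$th power. Hence $M_{j+K^2}\geq z_i$, and so $u_{j+K^2+1}\geq\max(z_i^2,g_D(z_i))$. After $K^2$ further steps this number has been at least squared, which proves the claim. It follows that $u_{s\ell}\geq z_\ell>\Delta$. So the classes $A_j$ with $0\leq j<s\ell$ contain all vertices $a$ with $\Delta_a>d^K$.

Let $B_j$ be the set of vertices of $B$ which have at least $r$ neighbours in $A_j$ in the graph $G_1$. Counting the edges of $G_1$ which meet these classes gives
$$\frac{d|B|}{2k+2}\leq d\sum_{j<s\ell}|B_j|+rs\ell|B|.$$
As $C$ is large, $rs\ell\leq d/(4k+4)$ and $d>4k+4$. Therefore
$$\sum_{j<s\ell}|B_j|\geq\frac{|B|}{4k+4}>\frac{|B|}{d}=\sum_{a\in A}\frac{\Delta_a}{d^2},$$
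and we can fix an index $j$ with $|B_j|>\sum_{a\in A_j}\Delta_a/d^2$.

For each $b\in B_j$, keep exactly $r$ of its edges to $A_j$ in $G_1$. In the resulting graph on $A_j\cup B_j$, as long as some $a\in A_j$ has degree less than $\Delta_a/d^2$, delete it together with all its neighbours. This does not exhaust $B_j$, so we are left with a non-empty graph $H$ in which all vertices from $B$ have degree $r$. Write $M=M_j$. Since $M\geq d$, we have $M\geq\max(kr,\lambda,T)$, and every vertex $a\in A_j$ of $H$ satisfies
\begin{equation} \label{eqn:range}
M^{K-2}\leq\Delta_a/M^2\leq d_H(a)\leq u_{j+1}.
\end{equation}
By (\ref{eqn:codeg}) and the inequality $\Delta_a>M^K$, distinct vertices $a,a'\in A_j$ of $H$ satisfy
\begin{equation} \label{eqn:codegH}
d_H(a,a')\leq kM^2d_H(a)M^{-K/k}=\frac{k\,d_H(a)}{M^{3r+1}}\leq\frac{d_H(a)}{rM^{3r}}.
\end{equation}

\medskip

\noindent\textbf{Case 1: the class is narrow,} that is, $u_{j+1}=u_jM=M^{K+1}$. By (\ref{eqn:range}) and (\ref{eqn:codegH}), we can apply Lemma \ref{lem:sample} with $M^3$ in place of $M$, with $\sigma=r/M^{K+1}$ and with $\theta(a)=r$ for all $a$. The resulting subgraph has maximum degree at most $12r$ and average degree greater than $r/2$. By Theorem \ref{thm:PRS} and the choice of $r$, it has a $k$-regular subgraph, contrary to our assumption.

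\medskip

\noindent\textbf{Case 2: the class is wide,} that is, $u_{j+1}=g_D(M)$. For each vertex $a\in A_j$ of $H$, let $x_a=d_H(a)/(\lambda M^r)$. By (\ref{eqn:range}),
$$k\leq M^2\leq M^{K-r-3}\leq x_a<g_D(M).$$
Let $t(a)$ be the largest element of $D$ which is at most $x_a$. Since $t(a)<g_D(M)$, the set $D$ has an element in $(t(a),Mt(a)]$, and this element must exceed $x_a$. Hence $x_a/M<t(a)\leq x_a$. In particular, $t(a)\geq M\geq T$ and
$$M^{-r-1}d_H(a)\leq\lambda t(a)\leq M^{-r}d_H(a).$$
So we can apply Lemma \ref{lem:sample} with $\sigma=M^{-r-1}$ and $\theta(a)=\lambda t(a)$. The resulting subgraph satisfies the hypotheses of Lemma \ref{lem:key}. It therefore has a non-empty subgraph in which every degree is either $k$ or one of the numbers $t(a)$. This is a $D$-subgraph of $G$.
\end{proof}

\section{The lower bound} \label{sec:lower}

We now place the layers of the Pyber--R\"odl--Szemer\'edi graph \cite{PRS95} in the gaps of $D$.

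\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $\ell=\ell_D(n)$. If $\ell=1$, then a tree on $n$ vertices has enough edges, so assume that $\ell\geq 2$. Let $N=\lfloor n/2\rfloor\geq n/3$ and $L=\lceil(\ell-1)/8\rceil\geq\ell/9$. For $1\leq j\leq L$, define
$$x_j=z_{8(j-1)},\qquad g_j=g_D(x_j),\qquad \Delta_j=x_jg_j.$$
Since $x_j\Delta_j=z_{8(j-1)+1}\leq n$, these are finite integers. By (\ref{eqn:z}) and the definition of $g_D$, we have
\begin{equation} \label{eqn:layers}
3\cdot 2^j\leq\Delta_j\leq N,\qquad D\cap(g_j,\Delta_j]=\emptyset,\qquad x_{j+1}\geq\Delta_j^{128}\quad\text{for } j<L.
\end{equation}

Take disjoint sets $B,A_1,\dots,A_L$ with $|B|=N$ and $|A_j|=\lceil 2N/\Delta_j\rceil\leq 3N/\Delta_j$. By (\ref{eqn:layers}), they have at most $2N\leq n$ elements in total. Form a random graph $G_0$ by joining every $b\in B$ to a uniformly random vertex of each $A_j$, independently. Obtain $G$ from $G_0$ by deleting, for each $j$, all edges at the vertices of $A_j$ whose degree exceeds $\Delta_j$.

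Given that $b$ is joined to $a\in A_j$, the expected number of other edges at $a$ is at most $\Delta_j/2$. By Markov's inequality, the edge $ab$ survives with probability at least $1/2$. Thus $\mathbb{E}[e(G)]\geq NL/2$. As $e(G)\leq NL$ always holds, with probability at least $1/3$ we have
\begin{equation} \label{eqn:many}
e(G)\geq NL/4\geq n\ell/108.
\end{equation}

For $1\leq m\leq N$, let $J=J(m)$ be the number of indices $j$ with $\Delta_j^{100}\leq N/m$. Let $\mathcal{E}_m$ be the following event: for some $e\geq 1.9m$, there are $e$ edges of $G_0$ between an $m$-element subset of $B$ and $A_1\cup\dots\cup A_J$ which have at most $e/3$ distinct ends outside $B$. This is impossible if $J=0$, so suppose that $J\geq 1$.

There are at most $(3N/m)^m$ choices for the subset of $B$, and at most $2^{Jm}$ choices for the set of pairs $(b,j)$ which specifies the edges. Reveal the ends of these edges one at a time. At least $2e/3$ of them must repeat an earlier end, and there are at most $2^{Jm}$ ways to choose which ones. Each repetition in $A_j$ has conditional probability at most $m/|A_j|\leq m\Delta_j/N\leq(m/N)^{0.99}$. Since $0.99\cdot 2e/3\geq 1.25m$ and $N/m\geq\Delta_J^{100}\geq 2^{100J}$, we obtain
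$$\mathbb{P}(\mathcal{E}_m)\leq\Big(3\cdot 4^J(m/N)^{1/4}\Big)^m\leq\big(3\cdot 2^{-23J}\big)^m\leq 10^{-m}.$$
These probabilities sum to less than $1/3$. So we can fix an outcome in which (\ref{eqn:many}) holds and none of the events $\mathcal{E}_m$ occurs.

Suppose that $G$ has a $D$-subgraph $H$, and let $m=|V(H)\cap B|$ and $J=J(m)$. As $H$ has minimum degree at least $3$, we have $e(H)\geq 3m$. For the same reason, and because $\mathcal{E}_m$ does not occur, fewer than $1.9m$ edges of $H$ meet $A_1\cup\dots\cup A_J$. At most $m$ edges of $H$ meet $A_{J+1}$, if this layer exists.

Finally, consider the layers with $j\geq J+2$, if there are any. The degrees of $H$ in $A_j$ belong to $D$ and are at most $\Delta_j$, so they are at most $g_j$ by (\ref{eqn:layers}). As $N/m<\Delta_{J+1}^{100}$, the number of edges of $H$ meeting these layers is at most
$$\sum_{j\geq J+2}|A_j|g_j\leq\sum_{j\geq J+2}\frac{3N}{x_j}\leq\frac{6N}{\Delta_{J+1}^{128}}<\frac{6m}{\Delta_{J+1}^{28}}<0.1m.$$
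Altogether $e(H)<3m$, which is a contradiction. Adding isolated vertices to $G$ gives the required $n$-vertex graph.
\end{proof}

\section{Concluding remarks} \label{sec:concluding}

Theorem \ref{thm:main} shows that the extremal function in the Erd\H os--Sauer problem is the largest member of a whole scale of growth rates.

\begin{theorem}
Let $w_1,w_2,\dots$ be integers with $w_1\geq 2$ and $w_{i+1}\geq w_i^2$ for all $i$. Then there is a set $D$ with $\min D=3$ such that $\ex(n,D)=\Theta\big(n\cdot|\{i:w_i\leq n\}|\big)$.
\end{theorem}

\begin{proof}
Let $D$ consist of the integers $q\geq 3$ which lie in none of the intervals $(w_{i+1},w_iw_{i+1}]$. For an integer $x\geq 2$, let $i$ be the least index with $w_i\geq x$. Then $g_D(x)=w_{i+1}$, and so $w_{i+1}<x^2g_D(x)\leq w_{i+2}$. By induction, $w_{2j}<z_j\leq w_{2j+1}$ for all $j\geq 1$. Hence $\ell_D(n)=\frac12|\{i:w_i\leq n\}|+O(1)$, and Theorem \ref{thm:main} applies.
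\end{proof}

\noindent
For instance, there is a set $D$ for which $\ex(n,D)/n$ grows like the inverse Ackermann function.

We end with three comments on the method and its limits.

\begin{itemize}
\item
The proof of the upper bound gives somewhat more than we stated. The subgraph that it finds is bipartite, and all degrees on one side are equal to $k$. Also, each vertex $v$ may be given its own set $D_v$ of admissible degrees, provided that $\min D_v=k$ for all $v$. The same proof works with $g_D$ replaced by $\min_v g_{D_v}$.

\item
We have not determined the best dependence of $C$ on $k$, and our argument is wasteful in this respect. For $D=\{k\}$ and large $n$, the optimal constant has order $k^2$ by \cite{CJMM}. It would be interesting to determine $\ex(n,D)$ up to an absolute constant factor for every $D$.

\item
Lemma \ref{lem:factor} covers the whole of one part of the graph, which suggests a spanning version of Corollary \ref{cor:linear}. For example, does every graph of sufficiently large edge-connectivity have a spanning subgraph in which every degree is a power of two greater than $2$? Our argument does not answer this question, as it relies on discarding vertices in order to make the resistances small.
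\end{itemize}

\begin{thebibliography}{99}

\bibitem{AALO18} V.~L. Alev, N.~Anari, L.~C. Lau and S.~Oveis Gharan. Graph clustering using effective resistance. arXiv:1711.06530.

\bibitem{AFK84} N.~Alon, S.~Friedland and G.~Kalai. Regular subgraphs of almost regular graphs. \emph{J. Combin. Theory Ser. B}, 37:79--91, 1984.

\bibitem{BF81} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3:1--8, 1981.

\bibitem{Bol77} B.~Bollob\'as. Cycles modulo $k$. \emph{Bull. London Math. Soc.}, 9:97--98, 1977.

\bibitem{Bow24} M.~Bownik. Selector form of Weaver's conjecture and frame sparsification. arXiv:2405.18235.

\bibitem{Bra18} P.~Br\"and\'en. Hyperbolic polynomials and the Kadison--Singer problem. arXiv:1809.03255.

\bibitem{CJMM} D.~Chakraborti, O.~Janzer, A.~Methuku and R.~Montgomery. Regular subgraphs at every density. arXiv:2411.11785.

\bibitem{Cor88} G.~Cornu\'ejols. General factors of graphs. \emph{J. Combin. Theory Ser. B}, 45:185--198, 1988.

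\bibitem{DK11} M.~Dinitz and R.~Krauthgamer. Fault-tolerant spanners: better and simpler. In \emph{Proceedings of PODC}, 2011.

\bibitem{Erd75} P.~Erd\H os. Some recent progress on extremal problems in graph theory. \emph{Congr. Numer.}, 14:3--14, 1975.

\bibitem{HO14} N.~J.~A. Harvey and N.~Olver. Pipage rounding, pessimistic estimators and matrix concentration. In \emph{Proceedings of SODA}, 2014.

\bibitem{JS23} O.~Janzer and B.~Sudakov. Resolution of the Erd\H os--Sauer problem on regular subgraphs. \emph{Forum Math. Pi}, 11:e19, 2023.

\bibitem{LM23} H.~Liu and R.~Montgomery. A solution to Erd\H os and Hajnal's odd cycle problem. \emph{J. Amer. Math. Soc.}, 36:1191--1234, 2023.

\bibitem{Lov72} L.~Lov\'asz. The factorization of graphs. II. \emph{Acta Math. Acad. Sci. Hungar.}, 23:223--246, 1972.

\bibitem{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

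\bibitem{MSS15} A.~W. Marcus, D.~A. Spielman and N.~Srivastava. Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.}, 182:327--350, 2015.

\bibitem{Pyb85} L.~Pyber. Regular subgraphs of dense graphs. \emph{Combinatorica}, 5:347--349, 1985.

\bibitem{PRS95} L.~Pyber, V.~R\"odl and E.~Szemer\'edi. Dense graphs without 3-regular subgraphs. \emph{J. Combin. Theory Ser. B}, 63:41--54, 1995.

\bibitem{SV08} H.~Shirazi and J.~Verstra\"ete. A note on polynomials and $f$-factors of graphs. \emph{Electron. J. Combin.}, 15:N22, 2008.

\bibitem{Tut52} W.~T. Tutte. The factors of graphs. \emph{Canad. J. Math.}, 4:314--328, 1952.

\bibitem{WY26} X.~Wang and G.~Yu. A solution to Erd\H os's problem on edge-disjoint cycles. arXiv:2612.49783.

\end{thebibliography}

\end{document}
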